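\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\op}{\bullet}
\newcommand{\cl}{\circ}

\title{Exceptional times for percolation under exclusion dynamics:\\ a short proof by comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Garban and Vanneuville proved that critical planar percolation has \textbf{exceptional times} when it evolves under the exclusion process with kernel $K^\alpha(x,y)\propto\|x-y\|_2^{-2-\alpha}$ and $\alpha>0$ is small. On the triangular lattice they also bounded the Hausdorff dimension of these times. We give a short proof of their theorem which requires no study of the geometry of the spectral sample. Using a local move that conserves the number of open sites, we bound the correlations of connection events under exclusion by their correlations under the \textbf{i.i.d.\ dynamics}, which were estimated by Garban, Pete and Schramm. The argument works for \textbf{every} $\alpha>0$ and for the \textbf{nearest-neighbour} exclusion process. On the triangular lattice it gives the exact dimension $31/36$.
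\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Dynamical percolation}

We work with two models: site percolation on the triangular lattice $\T$ and bond percolation on $\Z^2$. A \textbf{bit} is a site in the first model and an edge in the second, and $\calI$ is the set of bits. A configuration is an element of $\{-1,1\}^{\calI}$, where $1$ stands for open. Under $\Pro_p$ the bits are independent and open with probability $p$. Both models are critical at $p=1/2$, and $\Pro_{1/2}$-a.s.\ all clusters are finite.

The \textbf{i.i.d.\ dynamics} $(\omega(t))_{t\geq0}$ of H\"aggstr\"om, Peres and Steif \cite{HPS} starts from $\Pro_{1/2}$ and refreshes every bit independently at rate one. A time is \textbf{exceptional} if the configuration at that time contains an infinite open cluster. Schramm and Steif \cite{SS} showed that such times exist on $\T$. Garban, Pete and Schramm \cite{GPS} showed that their Hausdorff dimension is $31/36$ on $\T$, and that they also exist on $\Z^2$.

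\subsection{Percolation under exclusion dynamics}

\begin{defi}
Let $K$ be a symmetric transition matrix on $\calI$. The \textbf{$K$-exclusion dynamical percolation} $(\omega_K(t))_{t\geq0}$ is the stationary process, started from $\Pro_{1/2}$, in which each pair of bits $\{x,y\}$ exchanges its states at rate $K(x,y)$ (see Appendix~\ref{a.graphical}). We write $\calT$ for its set of exceptional times.
\end{defi}

Broman, Garban and Steif \cite{BGS} proved that crossing events are sensitive to some exclusion dynamics of growing range, and asked about exceptional times. Garban and Vanneuville \cite{GV} answered this question for the kernels
\[
K^\alpha(x,y)=c_\alpha\,\|x-y\|_2^{-2-\alpha}\qquad(x\neq y),
\]
where edges are identified with their midpoints and $c_\alpha$ is the normalizing constant. Their main result, \cite[Theorem~1.5]{GV}, states that $\calT\neq\emptyset$ a.s.\ in both models if $\alpha>0$ is small enough. It also states that on $\T$ the Hausdorff dimension $\dim\calT$ is an a.s.\ constant with
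\begin{equation}\label{e.GV}
1-\frac5{36}\Big(1-\frac{68}{21}\alpha\Big)^{-1}\leq\dim\calT\leq\frac{31}{36}\,.
\end{equation}
The lower bound is positive for $0<\alpha<217/816$. They left open the case of large $\alpha$ and that of the nearest-neighbour process. We are not aware of another proof of their theorem.

\subsection{Main result}

Write $x\sim y$ if $x$ and $y$ are adjacent sites of $\T$, or edges of $\Z^2$ that meet at a right angle. Our only assumption on the symmetric transition matrix $K$ is
\begin{equation}\label{e.kappa}
\kappa:=\inf_{x\sim y}K(x,y)>0\,.
\end{equation}

\begin{thm}\label{t.main}
Assume \eqref{e.kappa}. In both models, $\dim\calT$ is a.s.\ equal to a positive constant. In particular, exceptional times exist a.s. On $\T$, this constant is $31/36$.
\end{thm}

Every kernel $K^\alpha$ satisfies \eqref{e.kappa}, so Theorem~\ref{t.main} contains \cite[Theorem~1.5]{GV}, including \eqref{e.GV}. It also covers the logarithmic kernels of \cite[Proposition~1.6]{GV} and the nearest-neighbour process. On $\T$, it proves \cite[Conjecture~1.7]{GV} for all kernels that satisfy \eqref{e.kappa}.

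\paragraph{Organization of the paper.} Section~\ref{s.back} lists the results that we quote, states our comparison inequality (Theorem~\ref{t.comp}) and outlines its proof. Sections~\ref{s.upper} and~\ref{s.lower} deduce Theorem~\ref{t.main} by the usual first and second moment arguments. The comparison inequality, which is the new ingredient, is proved in Section~\ref{s.comp}. No result of \cite{GV} is used.

\section{Background and outline of proof}\label{s.back}

\subsection{The one-arm event and the i.i.d.\ estimate}

Let $f_R$ be the indicator of the event that an open path joins $0$ to $\partial[-R,R]^2$, and let $\alpha_1(R)=\E_{1/2}[f_R]$. We quote two static facts. The first is the standard consequence of the Russo--Seymour--Welsh theorem that $\alpha_1(R)\leq C\alpha_1(4R)$ for $R\geq1$. The second holds on $\T$ and is due to Smirnov and Werner \cite{SW}, building on \cite{Kesten,LSW}:
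\begin{equation}\label{e.theta}
\Pro_{1/2+\varepsilon}[0\leftrightarrow\infty]=\varepsilon^{5/36+o(1)}\qquad\text{as }\varepsilon\searrow0\,.
\end{equation}
We also quote one estimate on the i.i.d.\ dynamics.

\begin{thm}[\cite{GPS}]\label{t.GPS}
In both models there exist $\zeta\in(0,1)$ and $C<\infty$ such that, for all $R\geq1$ and $t\in(0,1]$,
\begin{equation}\label{e.GPS}
\E\big[f_R(\omega(0))f_R(\omega(t))\big]\leq C\,t^{-\zeta}\,\alpha_1(R)^2\,.
\end{equation}
On $\T$, one may take any $\zeta\in(5/36,1)$, with $C=C(\zeta)$.
\end{thm}

This is the estimate behind the exceptional times of \cite{GPS}, and it is the correlation form of Theorem~7.3 there.\footnote{In terms of Fourier--Walsh coefficients, the left side of \eqref{e.GPS} is $\sum_S\widehat f_R(S)^2e^{-t|S|}$. Theorem~7.3 of \cite{GPS} gives $\sum_{|S|<l}\widehat f_R(S)^2\leq C\alpha_1(R)^2/\alpha_1(\rho(l))$, where $\rho(l)=\inf\{r:r^2\alpha_4(r)\geq l\}$ and $\alpha_4$ is the alternating four-arm probability. The inequality $\alpha_1(r)\alpha_4(r)\geq c\,r^{\varepsilon-2}$ from the appendix of \cite{GPS} gives $1/\alpha_1(\rho(l))\leq Cl^{\zeta}$ for some $\zeta<1$. On $\T$, the arm exponents $5/48$ and $5/4$ of \cite{LSW,SW} give this for every $\zeta>5/36$. Summation by parts yields \eqref{e.GPS}.} A different proof is given by Tassion and Vanneuville \cite{TV}. The same theorem is an input of \cite{GV}, where several intermediate steps of its proof are also reused or adapted. We need only its statement.

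\subsection{Blocks and connection functions}\label{ss.blocks}

We index the vertices of both lattices by $\Z^2$. On $\T$, the neighbours of $v$ are then $v\pm e_1$, $v\pm e_2$ and $v\pm(e_1-e_2)$. Two bits \textbf{touch} if they are adjacent sites, or edges with a common endpoint. A \textbf{path} is a sequence of bits in which consecutive bits touch.

The \textbf{cell} of $v\in\Z^2$ consists of the site $v$ on $\T$, and of the two edges $\{v,v+e_1\}$ and $\{v,v+e_2\}$ on $\Z^2$. For $z\in\Z^2$, the cells of the vertices in $7z+\{0,\dots,6\}^2$ form a \textbf{block}. The blocks partition $\calI$, and each has $m$ bits, with $m=49$ or $m=98$. The \textbf{core} of a block is made of the $25$ cells indexed by $7z+\{1,\dots,5\}^2$. Its \textbf{rim} is made of the other $24$ cells. We use three facts about a block $B$.
\begin{enumerate}
\item[(B1)] A bit in the core of $B$ touches only bits of $B$.
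\item[(B2)] Any two bits in the rim of $B$ are joined by a path in that rim.
\item[(B3)] $B$ is connected for the relation $\sim$.
\end{enumerate}
These are clear on $\T$. On $\Z^2$, take $z=0$. The endpoints of core edges lie in $\{1,\dots,6\}^2$, and the edges at a vertex $v$ belong to the cells of $v$, $v-e_1$ and $v-e_2$. This gives (B1). The rim contains the cycle bounding $[0,6]^2$, and every rim edge has an endpoint on this cycle, which gives (B2). Finally, the two edges of a cell meet at a right angle, and so do suitable edges of two adjacent cells, which gives (B3).

\begin{defi}
Let $D$ be a finite union of blocks and let $U,V$ be sets of rim bits. The indicator of the event that some open path in $D$ starts in $U$ and ends in $V$ is called a \textbf{connection function}.
\end{defi}

For $R\in\{7,14,21,\dots\}$, let $g_R$ be the indicator of the event that $0$ is connected to a vertex $v$ with $\|v\|_\infty=R$, in the above coordinates. A vertex with a coordinate divisible by $7$ is neither a core site nor an endpoint of a core edge. So $g_R$ is a connection function, for any large enough $D$. Moreover $f_{2R}\leq g_R\leq f_{R/2}$. Since $\alpha_1(R/2)\leq C\alpha_1(2R)$, Theorem~\ref{t.GPS} gives
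\begin{equation}\label{e.GPSg}
\E\big[g_R(\omega(0))g_R(\omega(t))\big]\leq C\,t^{-\zeta}\,\E_{1/2}[g_R]^2\qquad(0<t\leq1).
\end{equation}

\subsection{Outline of proof and the comparison inequality}

The whole difficulty is to prove \eqref{e.GPSg} for $\omega_K$. The approach of \cite{GV} is to show that small spectral samples of $f_R$ cluster near the origin, and that long jumps destroy this clustering. We replace both steps by the following inequality.

\begin{thm}\label{t.comp}
Assume \eqref{e.kappa}. There exists $c=c(\kappa)\in(0,1]$ such that, for every connection function $f$ and every $t>0$,
\[
\E\big[f(\omega_K(0))f(\omega_K(t))\big]\leq\int_0^\infty e^{-u}\;\E\big[f(\omega(0))\,f\big(\omega(c\min(ut,1))\big)\big]\,du\,.
\]
\end{thm}

The proof rests on one observation. Seen from outside, a block with an open rim acts as if it were entirely open, and a block with a closed rim acts as if it were entirely closed. As the core is larger than the rim, one can pass from the first situation to the second \textbf{without changing the number of open bits}: it suffices to store the open bits in the core. We introduce an auxiliary \textbf{switch dynamics}, which performs only this move and its inverse, independently in each block. There are then two steps.
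\begin{enumerate}
\item[A.] \textbf{From switches to the i.i.d.\ dynamics.} A switch changes a connection function as much as any modification of the block can. So the switch dynamics decorrelates $f$ at least as fast as a slowed-down i.i.d.\ dynamics.
\item[B.] \textbf{From exclusion to switches.} A switch is a product of boundedly many exchanges. So the Dirichlet form of the exclusion process dominates a multiple of that of the switch dynamics, and the resolvents are ordered accordingly.
\end{enumerate}

The tools in these steps are classical. Step A is a Lindeberg replacement argument, and the switch is a local modification in the spirit of Aizenman and Grimmett \cite{AG}. Step B combines the path method of Diaconis and Saloff-Coste \cite{DSC} with the ordering principle of Peskun and Tierney \cite{Peskun,Tierney}. In the context of noise sensitivity, Forsstr\"om \cite{For} used the ordering of Dirichlet forms to show that exclusion sensitivity is preserved when edges are added to the underlying graph. What we add is the choice of the intermediate dynamics.

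\section{Warm-up: the upper bound on the dimension}\label{s.upper}

The following bound is \cite[Proposition~3.3]{GV}. The first moment argument goes back to \cite{HPS,SS}. Orienting the clocks makes the required domination immediate.

\begin{prop}\label{p.upper}
On $\T$, for any symmetric transition matrix $K$, a.s.\ $\dim\calT\leq31/36$.
\end{prop}

\begin{proof}
We use the construction of the exclusion process in which the closed sites are the particles. Each ordered pair $(x,y)$ has an independent Poisson clock of rate $K(x,y)$. When it rings, the states of $x$ and $y$ are exchanged if $x$ is closed and $y$ is open. Two sites in different states are thus exchanged at rate $K(x,y)$, so this process has the law of $\omega_K$.

If $x$ is open at some time in $[0,\varepsilon]$, then either it is open at time $0$ or one of the clocks $(x,\cdot)$ rings during $[0,\varepsilon]$. These events are independent for different $x$ and have probability at most $1/2+\varepsilon$. So the probability that a given site $v$ lies in an infinite cluster at some time in $[0,\varepsilon]$ is at most $\Pro_{1/2+\varepsilon}[0\leftrightarrow\infty]$.

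Let $N_n$ be the number of dyadic intervals of length $2^{-n}$ in $[0,1]$ that contain a time at which $v$ lies in an infinite cluster. Stationarity and \eqref{e.theta} give $\E[N_n]\leq2^{n(31/36+o(1))}$. For $\gamma>31/36$ it follows that $2^{-\gamma n}N_n\to0$ a.s., so this set of times has dimension at most $\gamma$. We conclude by a countable union over $v$ and over unit time intervals.
\end{proof}

\section{Exceptional times at criticality: proof of Theorem~\ref{t.main}}\label{s.lower}

Let $\zeta$ be as in Theorem~\ref{t.GPS}. For $t\in(0,1]$ we have $\min(ut,1)\geq t\min(u,1)$. Theorem~\ref{t.comp} and \eqref{e.GPSg} therefore give
\begin{equation}\label{e.corr}
\frac{\E\big[g_R(\omega_K(0))g_R(\omega_K(t))\big]}{\E_{1/2}[g_R]^2}\leq C\,(ct)^{-\zeta}\int_0^\infty e^{-u}\min(u,1)^{-\zeta}\,du=C'\,t^{-\zeta}\,,
\end{equation}
where $C'<\infty$ because $\zeta<1$. What remains is the second moment method of \cite[Sections~5 and~6]{SS}, which we include for completeness.

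Fix $\gamma\in(0,1-\zeta)$. For a measure $\mu$ on $[0,1]$, let $I(\mu)=\iint|t-s|^{-\gamma}\mu(ds)\mu(dt)$, and note that $\mu([0,1])^2\leq I(\mu)$. Let
\[
T_R=\{t\in[0,1]:g_R(\omega_K(t))=1\}\,,\qquad\mu_R(dt)=\frac{\mathbf 1_{T_R}(t)\,dt}{\E_{1/2}[g_R]}\,.
\]
By stationarity and \eqref{e.corr}, we have $\E[\mu_R([0,1])]=1$ and $\E[I(\mu_R)]\leq A$, where $A<\infty$ does not depend on $R$. The Paley--Zygmund and Markov inequalities give
\[
\Pro\big[\mu_R([0,1])\geq1/2\ \text{ and }\ I(\mu_R)\leq8A^2\big]\geq\frac1{4A}-\frac1{8A}=\frac1{8A}\,.
\]
So, with probability at least $1/(8A)$, this event occurs for infinitely many $R$. In that case the corresponding measures $\mu_R$ have bounded mass, and a subsequence converges weakly to some $\mu\neq0$. By lower semicontinuity $I(\mu)<\infty$. In particular, $\mu$ has no atoms.

The sets $T_R$ decrease with $R$, so $\mu$ is carried by $\bigcap_R\overline{T_R}$. Each set $\overline{T_R}\setminus T_R$ is finite, since $g_R$ depends on finitely many bits and each bit changes finitely often in $[0,1]$. Hence $\mu$ is carried by $\bigcap_RT_R$, which is contained in $\calT$. Frostman's energy criterion now gives $\dim\calT\geq\gamma$.

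This holds with positive probability, and $\dim\calT$ is a.s.\ constant by Lemma~\ref{l.graphical}(ii). So $\dim\calT\geq1-\zeta>0$ a.s. On $\T$ we let $\zeta\searrow5/36$ and apply Proposition~\ref{p.upper}. \qed

\section{Comparison with the i.i.d.\ dynamics: proof of Theorem~\ref{t.comp}}\label{s.comp}

Fix a connection function $f$, with data $D,U,V$, and a finite union of blocks $\Lambda\supseteq D$. We work in the finite-dimensional space $L^2(\{-1,1\}^\Lambda,\Pro_{1/2})$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$.

\subsection{The switch dynamics}

We single out two configurations of a block (Figure~\ref{f.switch}). In $\eta^+$, the rim is open and the core is closed. In $\eta^-$, the rim and the central cell are closed and the other $24$ cells are open. The two configurations have the same number of open bits.

\begin{figure}[ht]
\[
\setlength{\arraycolsep}{4pt}
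\eta^+=\begin{array}{|ccccccc|}\hline
\op&\op&\op&\op&\op&\op&\op\\
\op&\cl&\cl&\cl&\cl&\cl&\op\\
\op&\cl&\cl&\cl&\cl&\cl&\op\\
\op&\cl&\cl&\cl&\cl&\cl&\op\\
\op&\cl&\cl&\cl&\cl&\cl&\op\\
\op&\cl&\cl&\cl&\cl&\cl&\op\\
\op&\op&\op&\op&\op&\op&\op\\\hline
\end{array}
\qquad\longleftrightarrow\qquad
\eta^-=\begin{array}{|ccccccc|}\hline
\cl&\cl&\cl&\cl&\cl&\cl&\cl\\
\cl&\op&\op&\op&\op&\op&\cl\\
\cl&\op&\op&\op&\op&\op&\cl\\
\cl&\op&\op&\cl&\op&\op&\cl\\
\cl&\op&\op&\op&\op&\op&\cl\\
\cl&\op&\op&\op&\op&\op&\cl\\
\cl&\cl&\cl&\cl&\cl&\cl&\cl\\\hline
\end{array}
\]
\caption{The switch. Each side has $24$ open cells, drawn as $\op$.}\label{f.switch}
\end{figure}

\begin{lem}\label{l.extremal}
For every block $B$, every configuration $\eta$ on $B$ and every configuration $\xi$ outside $B$,
\[
f(\eta^-,\xi)\leq f(\eta,\xi)\leq f(\eta^+,\xi)\,.
\]
\end{lem}

\begin{proof}
We may assume that $B\subseteq D$. Consider a path in $D$ from $U$ to $V$ that meets $B$. Its first and last bits in $B$ belong to the rim, because each of them either lies in $U\cup V$ or touches a bit outside $B$, and (B1) applies.

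It follows that a path from $U$ to $V$ which is open in $(\eta^-,\xi)$ avoids $B$. It is then also open in $(\eta,\xi)$. Next, take a path from $U$ to $V$ which is open in $(\eta,\xi)$. If it meets $B$, use (B2) to replace the portion between its first and last bits in $B$ by a path in the rim. The result is open in $(\eta^+,\xi)$.
\end{proof}

Let $\tau_B$ be the involution of $\{-1,1\}^\Lambda$ which turns $\eta^+$ into $\eta^-$ and $\eta^-$ into $\eta^+$ on the block $B$, and does nothing if $B$ is in any other state. In the \textbf{switch dynamics}, each $\tau_B$ is applied at rate one, independently over $B\subseteq\Lambda$. Let $\sigma_{xy}$ be the involution which exchanges the states of $x$ and $y$. The switch dynamics and the exclusion process restricted to $\Lambda$ have semigroups $e^{-tM}$ and $e^{-tL}$, where
\[
Mh=\sum_{B\subseteq\Lambda}(h-h\circ\tau_B)\,,\qquad Lh=\sum_{\{x,y\}\subseteq\Lambda}K(x,y)\,(h-h\circ\sigma_{xy})\,.
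\]
All these involutions preserve the uniform measure. So $M$ and $L$ are symmetric and nonnegative, with
\begin{equation}\label{e.forms}
\langle h,Mh\rangle=\frac12\sum_{B\subseteq\Lambda}\|h-h\circ\tau_B\|^2,\qquad\langle h,Lh\rangle=\frac12\sum_{\{x,y\}\subseteq\Lambda}K(x,y)\,\|h-h\circ\sigma_{xy}\|^2.
\end{equation}

\subsection{Step A: from switches to the i.i.d.\ dynamics}

\begin{lem}\label{l.A}
Let $b=2^{-m}/m$. If $0\leq s\leq b\min(t,1)$, then
\[
\langle f,e^{-tM}f\rangle\leq\E\big[f(\omega(0))f(\omega(s))\big]\,.
\]
\end{lem}

\begin{proof}
Let $(X,Y)$ be the states of one block at times $0$ and $t$ in the stationary switch dynamics. Let $(X',Y')$ be its states at times $0$ and $s$ in the i.i.d.\ dynamics. Both pairs are exchangeable with uniform marginals. We have $X\neq Y$ exactly when $X\in\{\eta^+,\eta^-\}$ and the clock of the block rings an odd number of times. Hence
\begin{equation}\label{e.diff}
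\Pro[X\neq Y]=2^{-m}(1-e^{-2t})\geq\tfrac12\,2^{-m}\min(t,1)\geq\tfrac12\,ms\geq\Pro[X'\neq Y']\,.
\end{equation}

In both dynamics the blocks are independent. We pass from one side of the lemma to the other by replacing the copy of $(X,Y)$ by a copy of $(X',Y')$ in one block at a time. It is enough to show that each replacement can only increase the expectation.

Let $B$ be the current block, and condition on the two configurations $\xi_1,\xi_2$ outside $B$. With $\phi=f(\cdot,\xi_1)$ and $\psi=f(\cdot,\xi_2)$, we must show that
\begin{equation}\label{e.oneblock}
\E[\phi(X)\psi(Y)]\leq\E[\phi(X')\psi(Y')]\,.
\end{equation}
By exchangeability,
\[
\E[\phi(X)\psi(Y)]=\E_{1/2}[\phi\psi]-\tfrac12\,\E\big[(\phi(X)-\phi(Y))(\psi(X)-\psi(Y))\big]\,,
\]
and the same identity holds for $(X',Y')$. Let $\delta=(\phi(\eta^+)-\phi(\eta^-))(\psi(\eta^+)-\psi(\eta^-))$. By Lemma~\ref{l.extremal}, both $\phi$ and $\psi$ are maximal at $\eta^+$ and minimal at $\eta^-$. So $\delta\geq0$ and
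\[
\E\big[(\phi(X')-\phi(Y'))(\psi(X')-\psi(Y'))\big]\leq\delta\,\Pro[X'\neq Y']\,.
\]
On the other hand, $X\neq Y$ forces $\{X,Y\}=\{\eta^+,\eta^-\}$, so
\[
\E\big[(\phi(X)-\phi(Y))(\psi(X)-\psi(Y))\big]=\delta\,\Pro[X\neq Y]\,.
\]
Thus \eqref{e.oneblock} follows from \eqref{e.diff}.
\end{proof}

\subsection{Step B: from exclusion to switches}

\begin{lem}\label{l.B}
There exists $a=a(\kappa)\in(0,1]$ such that $\langle h,Lh\rangle\geq a\,\langle h,Mh\rangle$ for all $h$.
\end{lem}

\begin{proof}
Fix a block $B\subseteq\Lambda$. By (B3), the transpositions of pairs $x\sim y$ in $B$ generate all permutations of $B$. Since $\eta^+$ and $\eta^-$ have equally many open bits, some product $\sigma=\sigma_\ell\circ\dots\circ\sigma_1$ of such exchanges turns $\eta^+$ into $\eta^-$. By translation, we can use the same $\ell$ for all blocks.

The function $h-h\circ\tau_B$ vanishes unless $B$ is in state $\eta^+$ or $\eta^-$, and these two states contribute equally to its squared norm. When $B$ is in state $\eta^+$, the maps $\tau_B$ and $\sigma$ agree. Using a telescoping sum and the invariance of the measure under each $\sigma_i$, we obtain
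\begin{align*}
\|h-h\circ\tau_B\|^2\leq2\,\|h-h\circ\sigma\|^2&\leq2\Big(\sum_{i=1}^\ell\|h-h\circ\sigma_i\|\Big)^2\\
&\leq\frac{2\ell^2}{\kappa}\sum_{\{x,y\}\subseteq B}K(x,y)\,\|h-h\circ\sigma_{xy}\|^2\,.
\end{align*}
We sum over the blocks, which are disjoint, and use \eqref{e.forms}. This gives the lemma with $a=\kappa/(2\ell^2)$.
\end{proof}

\subsection{End of the proof}

For a positive definite symmetric operator $Q$ we have
\[
\langle f,Q^{-1}f\rangle=\sup_h\big(2\langle f,h\rangle-\langle h,Qh\rangle\big)\,,
\]
so this quantity decreases when the quadratic form of $Q$ increases. We apply the inequality $e^{-\lambda}\leq(1+\lambda)^{-1}$ to the eigenvalues of $tL$, and then use Lemma~\ref{l.B}:
\[
\langle f,e^{-tL}f\rangle\leq\langle f,(1+tL)^{-1}f\rangle\leq\langle f,(1+atM)^{-1}f\rangle=\int_0^\infty e^{-u}\,\langle f,e^{-autM}f\rangle\,du\,.
\]
Let $c=ab$. Since $c\min(ut,1)\leq b\min(aut,1)$, Lemma~\ref{l.A} gives
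\[
\langle f,e^{-autM}f\rangle\leq\E\big[f(\omega(0))\,f\big(\omega(c\min(ut,1))\big)\big]\,.
\]
This bound does not depend on $\Lambda$. By Lemma~\ref{l.graphical}(i), $\langle f,e^{-tL}f\rangle$ converges to $\E[f(\omega_K(0))f(\omega_K(t))]$ as $\Lambda\uparrow\calI$. Theorem~\ref{t.comp} follows. \qed

\begin{rem}
On $\T$, the indicator of the left-right crossing of the rhombus $\{0,\dots,7n-1\}^2$ is a connection function. Subtract $\E_{1/2}[f]^2$ from both sides of Theorem~\ref{t.comp} and use dominated convergence. The noise sensitivity of these crossings \cite{BKS,GPS} then implies their sensitivity to the nearest-neighbour exclusion process, a case raised in \cite{BGS}.
\end{rem}

\section{Open questions}

\begin{enumerate}
\item \textbf{Degenerate kernels.} Conjecture~1.7 of \cite{GV} concerns every symmetric transition matrix that vanishes on the diagonal. We have not proved it in that generality. For instance, if $K$ is supported on a perfect matching of the bits, then Lemma~\ref{l.B} fails.
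\item \textbf{The dimension on $\Z^2$.} The value $31/36$ is conjectured there too. Our proof transfers any exponent $\zeta<1$ in \eqref{e.GPS} to the exclusion process, but it gives no information on the best such exponent.
\end{enumerate}

\appendix

\section{Appendix: two standard facts on the graphical construction}\label{a.graphical}

We recall the stirring construction (see \cite{Liggett} or \cite[Appendix~A]{GV}). Each pair $\{x,y\}$ has a Poisson clock of rate $K(x,y)$. The clocks are independent of each other and of $\omega_K(0)$. The \textbf{backward trajectory} from $(x,t)$ runs down to time $0$ and jumps across every ring that involves its current position. Almost surely, all these trajectories make finitely many jumps, and those issued from distinct bits at the same time never meet. The state $\omega_K(t)_x$ is the initial state of the bit at which the trajectory from $(x,t)$ ends.

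\begin{lem}\label{l.graphical}
\begin{enumerate}
\item[(i)] Let $\omega_K^\Lambda$ be built from the clocks of the pairs contained in $\Lambda$ only. If $f$ depends on finitely many bits, then $\E[f(\omega^\Lambda_K(0))f(\omega^\Lambda_K(t))]\to\E[f(\omega_K(0))f(\omega_K(t))]$ as $\Lambda\uparrow\calI$.
\item[(ii)] The dimension $\dim\calT$ is a.s.\ constant.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The backward trajectories from time $t$ of the bits on which $f$ depends visit an a.s.\ finite set. Once $\Lambda$ contains this set, $f(\omega_K^\Lambda(t))=f(\omega_K(t))$. Bounded convergence concludes.

(ii) Delete finitely many clocks and set finitely many initial states to $-1$. For any $t$, finitely many rings in $[0,t]$ are deleted, and each of them lies on at most two backward trajectories from time $t$. So $\omega_K(t)$ is modified at finitely many bits, which does not affect the existence of an infinite cluster. Hence $\calT$ is unchanged. Its dimension is therefore a tail variable of the countable independent family formed by the clocks and the initial states, and Kolmogorov's $0$--$1$ law applies.
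\end{proof}

\end{document}
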